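\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{theorem*}{Theorem}
\newtheorem*{corollary*}{Corollary}
\newtheorem*{conjecture*}{Conjecture}
\theoremstyle{definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem*{remark*}{Remark}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\bA}{\mathbf A}
\newcommand{\bT}{\mathbf T}
\newcommand{\bL}{\mathbf L}
\newcommand{\sA}{\mathscr A}
\newcommand{\sB}{\mathscr B}
\newcommand{\sD}{\mathscr D}
\newcommand{\sO}{\mathscr O}
\newcommand{\sT}{\mathscr T}
\newcommand{\sV}{\mathscr V}
\newcommand{\sX}{\mathscr X}
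\newcommand{\sY}{\mathscr Y}
\newcommand{\HH}{\mathrm H}
\newcommand{\RR}{\mathrm R}
\newcommand{\red}{\mathrm{red}}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\sm}{sum}
\DeclareFontFamily{U}{wncy}{}
\DeclareFontShape{U}{wncy}{m}{n}{<->wncyr10}{}
\DeclareSymbolFont{mcy}{U}{wncy}{m}{n}
\DeclareMathSymbol{\Sha}{\mathord}{mcy}{"58}

\begin{document}

\title{The $\ell$-adic variational Tate conjecture for divisors}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14C25 (Primary) 14F22, 14G17, 11G10, 11J95 (Secondary)}
\keywords{Variational Tate conjecture, positive characteristic, Brauer groups, Tate--Shafarevich groups, transcendence methods}

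\begin{abstract}
We prove the $\ell$-adic variational Tate conjecture for divisors in characteristic $p>0$. In a smooth projective family, a flat class of degree $2$ that is a $\Q_\ell$-linear combination of divisor classes on one fibre is such a combination on every fibre. Hence the Tate conjecture for divisors passes from a single closed fibre, smooth or semistable, to the generic fibre. We also deduce that the Tate--Shafarevich group of Sa\"idi and Tamagawa has finite $\ell$-primary part in characteristic $p$. The proof is a transcendence argument on the square of a torsor under an abelian scheme.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

\subsection*{The Tate conjecture and its variational form}

Fix distinct primes $p$ and $\ell$. For a variety $X$ over an algebraically closed field of characteristic $p$, call a class in $\HH^2(X,\Q_\ell(1))$ \emph{algebraic} if it lies in the $\Q_\ell$-span of the first Chern classes of line bundles. Tate's conjecture for divisors \cite{Tate} reads as follows.

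\begin{conjecture*}[$\mathrm T^1(X,\ell)$]
If $X$ is smooth and projective over a finitely generated field $K$, then every Galois-invariant class in $\HH^2(X_{\bar K},\Q_\ell(1))$ is algebraic.
\end{conjecture*}

It implies the following $\ell$-adic counterpart of Grothendieck's variational Hodge conjecture \cite{GrothendieckDR}.

\begin{conjecture*}[$\mathrm{VT}^1(f,\ell)$]
Let $f\colon\sX\to S$ be smooth and projective, where $S$ is a connected variety over an algebraically closed field. If a section $\xi\in\HH^0(S,\RR^2f_*\Q_\ell(1))$ is algebraic at one closed point of $S$, then it is algebraic at every geometric point.
\end{conjecture*}

In characteristic $0$, this follows from the theorem of the fixed part and the Lefschetz $(1,1)$-theorem. In characteristic $p$ there are two difficulties. An $\ell$-adic class gives no control of the obstruction to deforming a line bundle. Moreover, the flat algebraic classes on a fibre $\sX_s$ form a subspace of $\NS(\sX_s)\otimes\Q_\ell$ that has no evident reason to be defined over $\Q$.

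\subsection*{Main Theorems}

\subsubsection*{Deformation of algebraic classes}

\begin{theorem*}[A]
Conjecture $\mathrm{VT}^1(f,\ell)$ holds in characteristic $p$ for every $f$ and every $\ell\neq p$.
\end{theorem*}

We deduce this from a statement in which the special fibre may be singular, reducible or non-reduced.

\begin{theorem*}[B]
Let $B$ be a smooth connected curve over an algebraically closed field $k$ of characteristic $p$, and put $K=k(B)$. Let $\sX\to B$ be a projective morphism whose generic fibre $X$ is smooth and geometrically connected. Let $\xi\in\HH^2(\sX,\Q_\ell(1))$. If the restriction of $\xi$ to $(\sX_s)_\red$ is algebraic for one $s\in B(k)$, then its restriction to $X_{\bar K}$ is algebraic.
\end{theorem*}

\begin{remark*}
The closest earlier result is Morrow's theorem \cite{Morrow} that a line bundle, taken with $\Q$-coefficients, deforms if its \emph{crystalline} Chern class is flat. Lazda and P\'al \cite{LazdaPal} extended it to semistable families. They also showed that over a formal disc it fails with $\Q_p$-coefficients. Ambrosi \cite{Ambrosi} used Morrow's theorem to show that the Picard number does not jump at $\ell$-adically Galois generic points. For abelian schemes, Theorem~A follows from Zarhin's theorem \cite{Zarhin}. To our knowledge the general case was open, even for a class with rational coefficients. Our proof does not use crystalline cohomology.
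\end{remark*}

\subsubsection*{The Tate conjecture for divisors}

\begin{corollary*}[C]
Let $\F$ be a finite field of characteristic $p$, and let $X$ be a smooth projective geometrically connected variety over a finitely generated extension of $\F$. Then $\mathrm T^1(X,\ell)$ holds in each of the following cases.
\begin{enumerate}
\item $X$ is the generic fibre of a smooth projective family over a smooth connected $\F$-variety, and one closed fibre satisfies $\mathrm T^1$.
\item $X$ is the generic fibre of a projective morphism from a smooth $\F$-variety to a smooth curve, and one reduced closed fibre is a simple normal crossings divisor whose components satisfy $\mathrm T^1$.
\end{enumerate}
\end{corollary*}

Case (2) is unconditional if, for example, the components of one semistable fibre are rational varieties.

\begin{corollary*}[D]
Let $X$ be a smooth connected projective variety of dimension at least $3$ over an algebraically closed field of characteristic $p$. Let $D$ be an effective ample divisor. A class in $\HH^2(X,\Q_\ell(1))$ is algebraic if its restriction to $D_\red$ is algebraic.
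\end{corollary*}

\begin{remark*}
De Jong and Morrow reduced $\mathrm T^1$ over finite fields to the case of surfaces \cite[Thm.\,4.3]{Morrow}. Corollary~D is a statement of this kind for an individual class and an arbitrary ample divisor. We do not prove $\mathrm T^1$ for surfaces over finite fields.
\end{remark*}

\subsubsection*{Tate--Shafarevich groups}

\begin{theorem*}[E]
Let $S\subseteq\PP^N$ be a smooth geometrically connected quasi-projective variety of dimension at least $2$ over a finite field $\F$ of characteristic $p$. Let $\sA\to S$ be an abelian scheme. There is a dense open subset $\Omega$ of the dual projective space such that, for every closed point $H\in\Omega$, restriction to the hyperplane section $S_H$ is an injection
\[
V_\ell\HH^1(S,\sA)\longrightarrow V_\ell\HH^1(S_H,\sA).
\]
\end{theorem*}

Let $\Gamma$ be a smooth geometrically connected curve over a field $k$, with function field $K$. Let $A$ be the generic fibre of an abelian scheme over $\Gamma$. Following Sa\"idi and Tamagawa \cite{SaidiTamagawa}, put
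\[
\Sha_\Gamma(A)=\ker\Big(\HH^1(K,A)\longrightarrow\prod_x\HH^1(K_x,A)\Big),
\]
where $K_x$ runs over the completions at the closed points of $\Gamma$.

\begin{corollary*}[F]\leavevmode
\begin{enumerate}
\item If $k$ is infinite and finitely generated of characteristic $p$, then $\Sha_\Gamma(A)(\ell)$ is finite for every $\ell\ne p$.
\item In the situation of Theorem~E, suppose that the rank part of the Birch--Swinnerton-Dyer conjecture holds for $\sA$ over the function field of $S_H$, for one closed point $H\in\Omega$. Then it holds over the function field of $S$.
\end{enumerate}
\end{corollary*}

\begin{remark*}
Sa\"idi and Tamagawa proved (1) for essentially isotrivial $A$. They conjectured that their discrete Selmer group always equals $A(K)$, and showed that this follows from the finiteness in (1). So their conjecture holds in positive characteristic. For related finiteness results on commutative group schemes see \cite{HarariSzamuely,RapinchukRoy}. Part (2) relies on the work of Ertl, Keller and Qin \cite{EKQ}. We make no claim about $p$-primary parts.
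\end{remark*}

\subsection*{Outline of proofs}

We reduce Theorem~B to surfaces and choose a Lefschetz pencil. As in the work of Artin and Swinnerton-Dyer \cite{ASD}, a class that is not algebraic gives torsors $\sT$ of unbounded order under an abelian scheme over an open subset of $\PP^1_K$. In Section~\ref{sec:variational} we apply Dirichlet's approximation theorem to the $\ell$-adic coefficients of $\xi$ on the special fibre. This shows that bounded multiples of these torsors have an analytic section $\sigma$, of very small growth, over a very large $s$-adic domain.

Sections~\ref{sec:metrics}--\ref{sec:torsors} show that such a torsor has bounded order. The plan is that of a transcendence proof, as in \cite{MasserWustholz,Bost}. Such proofs normally start from a rational point on the analytic germ, and here there is none. The new step is to work on $\sT\times\sT$. The germ $\sigma\times\sigma$ meets the diagonal of a fibre, which is a rational subvariety, and vanishing along this diagonal imposes few conditions.

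In Section~\ref{sec:auxiliary} we construct an auxiliary section with such vanishing, by a slope computation as in \cite{Bost}. In Section~\ref{sec:torsors} we show that it is small along $\sigma\times\sigma$. An interpolation determinant in the manner of Laurent \cite{Laurent} then produces a point of high multiplicity on the generic fibre. A zero estimate in the manner of Philippon \cite{Philippon} turns this point into a bound for the order of $\sT$. Section~\ref{sec:applications} contains the applications.

The rationality of a space of Tate classes is also the central point of Xie and Yang's recent proof of the isogeny theorem over number fields \cite{XieYang}. They obtain it from equidistribution.

\subsection*{Notation and Terminology}

\subsubsection*{Fields}
Let $K=k(B)$ be as in Theorem~B. Its places $v$ are the closed points of the smooth completion of $B$, and $|x|_v=\exp(-\ord_vx)$. We write $\C_v$ for a sufficiently large complete algebraically closed extension of $K_v$. If a quantity is defined over a finite extension $K_1$, then $\sum_v$ denotes the sum over $v$ of its average over the $K$-embeddings $K_1\to\C_v$. The product formula holds with this convention.

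\subsubsection*{Heights}
For a vector $F$, we let $|F|_v$ be the largest absolute value of its coordinates, and put $h(F)=\sum_v\log|F|_v$. The height of a subspace is that of its Pl\"ucker vector.

\subsubsection*{Cohomology}
Cohomology is \'etale. For an affinoid $U$ we take the cohomology of $\Spec\sO(U)$.

\subsubsection*{Abelian groups}
We write $M(\ell)$ for the $\ell$-primary torsion of $M$, and $V_\ell M=(\varprojlim M[\ell^i])\otimes\Q$.

\section{Canonical metrics and torsors}\label{sec:metrics}

This section contains the local estimates for the transcendence argument. What matters is that the radii and the leading constants do not depend on the torsor or on its order.

\subsection{Canonical metrics}

\begin{notation}\label{not:setup}
In Sections~\ref{sec:metrics}--\ref{sec:torsors}, $S=\Spec K[t,1/q(t)]$ is a dense open subset of the affine line, and $\sA\to S$ is an abelian scheme of relative dimension $g\geqslant1$. Choose a symmetric rigidified line bundle $\Theta$ on $\sA$, with sections $X_0,\dots,X_N$ that define a closed immersion into $\PP^N_S$. Let $\chi$ be the dimension of $\HH^0(\Theta)$ on a fibre.

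We may shrink $S$, change the $X_i$, and translate $t$ by an element of $k$. So we assume the following:
\begin{itemize}
\item $q(0)\ne0$;
\item on the zero section, $X_0=1$ and $X_1=\dots=X_N=0$;
\item $u_i=X_i/X_0$, for $1\leqslant i\leqslant g$, are \'etale coordinates along the zero section.
\end{itemize}
\end{notation}

At each place, we give $\Theta$ its canonical metric on every fibre \cite[\S9.5]{BombieriGubler}. For points $Y,Y'$ of $\sA$ with values in a scheme or analytic space over $S$, write
\[
\Theta_Y=Y^*\Theta,\qquad\langle Y,Y'\rangle=\Theta_{Y+Y'}\otimes\Theta_Y^{-1}\otimes\Theta_{Y'}^{-1}.
\]
For integers $n_i$, the theorem of the cube gives an isometry
\begin{equation}\label{eq:cube}
\Theta_{\sum n_iY_i}\cong\bigotimes_i\Theta_{Y_i}^{n_i^2}\otimes\bigotimes_{i<j}\langle Y_i,Y_j\rangle^{n_in_j}.
\end{equation}
We use two further standard properties.
\begin{itemize}
\item[(M1)] The function $\log\max_i\|X_i\|_v$ is bounded over every affinoid in $S$. For almost all $v$ it vanishes over the disc $|t|_v<1$. On a given fibre it also vanishes for almost all $v$.
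\item[(M2)] If $x$ is a torsion point of a fibre and $0\neq\lambda\in\Theta_x$, then $\sum_v\log\|\lambda\|_v=0$.
\end{itemize}

\begin{lemma}\label{lem:polydisc}
There are $\varphi_1,\dots,\varphi_r\in\sO(S)$ and $C_0\geqslant1$ with the following property. Let $z$ be a point of $S$ over a complete algebraically closed extension of $K$ in which $k$ is trivially valued. Put $\rho(z)=\max(1,|\varphi_1(z)|,\dots,|\varphi_r(z)|)^{-C_0}$.
\begin{enumerate}
\item For $\rho<\rho(z)$, the formal inverse $u\mapsto y(z,u)$ of the coordinates $u=(u_1,\dots,u_g)$ converges for $|u|\leqslant\rho$. Its image $P_z(\rho)$ is a subgroup of $\sA_z$, on which $\|X_0\|=1$.
\item For some $\rho_0>0$, depending on $z$, every coset of $P_z(\rho_0)$ lies in a single residue class of $\PP^N$.
\end{enumerate}
\end{lemma}

\begin{proof}
Expand the following as power series over $\sO(S)$: the functions $X_i/X_0$, the group law, the inverse, and the function $\phi=1+\cdots$ defined by $[2]^*X_0=\phi X_0^4$. All of them arise from the implicit function theorem. So, as in Eisenstein's theorem, their coefficients of degree $j$ are polynomials over $k$ of degree at most $C'j$ in finitely many elements $\varphi_i$.

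Take $C_0=2C'$. On the polydisc $|u|\leqslant\rho<\rho(z)$ the series converge, the group operations preserve the polydisc, and $|X_i/X_0|<1$ for $i>0$. Also $|\phi|=1$ there. By (M1), $\log\|X_0\|$ is bounded on $P_z(\rho)$. It is multiplied by $4$ under $[2]$, so it is zero. This proves (1).

Addition on $\sA_z$ is given by finitely many tuples of bihomogeneous forms without a common zero. By the Nullstellensatz, the largest of these forms is bounded away from $0$ on normalised coordinates. Hence addition is Lipschitz for the chordal metric, which gives (2).
\end{proof}

\subsection{Charts and small sections on a torsor}

Let $m$ be a power of $\ell$ and $c\in\HH^1(S,\sA[m])$. The induced $\sA$-torsor $\sT=\sT_c$ comes with a finite \'etale morphism
\[
\pi\colon\sT\to\sA,\qquad\pi(x+y)=\pi(x)+my.
\]
We normalise the sign of the Kummer map $\partial$ so that $c|_W=\partial Q$ if and only if $\sT$ has a section $\sigma$ over $W$ with $\pi\sigma=Q$. Put $L=\pi^*\Theta$, with the induced metrics. On geometric fibres, $L$ is numerically $m^2\Theta$.

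Call a point $x$ of a fibre \emph{special} if $\pi(x)$ is torsion of $\ell$-power order. Special points are Zariski dense in every fibre. Through a special point $x\in\sT_0(\bar K)$ there is a unique formal section $x(t)$ with $\pi x(t)$ torsion of $\ell$-power order. It defines a formal chart over $\bar K$,
\[
\iota_x(t,u)=x(t)+y(t,u).
\]

\begin{lemma}\label{lem:charts}
There are radii $r_v\in(0,1]$, equal to $1$ for almost all $v$ and independent of $m$, $c$ and $x$, such that $\iota_x$ converges for $|t|_v,|u|_v<r_v$. On each smaller closed polydisc, $\iota_x^*L$ has a frame of constant norm.
\end{lemma}

\begin{proof}
Choose $r_v$ so that the disc $|t|<r_v$ over $\C_v$ lies in an affinoid of $S$, the cover $\sA[\ell]$ splits over it, and $\rho(t)\geqslant r_v$ on it. By spreading out, we can take $r_v=1$ for almost all $v$.

Over this disc, the monodromy group of $\pi^{-1}(\sA[\ell^i])$ is an $\ell$-group. A closed disc has no nontrivial cyclic cover of degree $\ell$, because its Picard group is trivial and its units are $\ell$-th powers. So $\pi^{-1}(\sA[\ell^i])$ splits, and $x(t)$ converges.

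We have $\pi\iota_x=\tau+my$, where $\tau$ is a torsion section. By \eqref{eq:cube}, some power of $\iota_x^*L$ is isometric to the same power of $\Theta_{my}$. The latter has the frame $X_0$ of norm $1$, by Lemma~\ref{lem:polydisc}. On a closed polydisc, line bundles are trivial and units have constant absolute value. So every frame of $\iota_x^*L$ has constant norm.
\end{proof}

For an integer $b\geqslant1$ we always write
\[
a=bm^2.
\]

\begin{lemma}\label{lem:basis}
The space $\HH^0(\sT_{K(t)},L^b)$ has dimension $\chi a^g$. It has a basis $\sB_b$, consisting of sections over $\sT$, such that
\[
\log\|f\|_v\leqslant C_vb+O_v(1)\qquad(f\in\sB_b)
\]
over each of the following regions: the discs $|t|<r_v$; a given fibre; a given affinoid at a given place. Here $C_v$ depends only on $(\sA,\Theta)$ and the region, the term $O_v(1)$ is independent of $b$, and both vanish for almost all $v$.
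\end{lemma}

\begin{proof}
The dimension is given by Riemann--Roch. The module $\bigoplus_{b\geqslant 0}\HH^0(\sT_{K(t)},L^b)$ is finitely generated over $K(t)[X_0,\dots,X_N]$. Choose homogeneous generators that extend to $\sT$. Then choose $\sB_b$ among the products of a generator with a monomial. The monomials are bounded by (M1), and the finitely many generators account for $O_v(1)$.
\end{proof}

\section{The auxiliary section}\label{sec:auxiliary}

We construct a section on $\sT\times_K\sT$ that has small height and small degree in the base variables $t,t'$, and that vanishes to high order along the diagonal of one fibre.

Put $\kappa=\deg q+1$, and fix a rational number $\gamma\in(0,1]$ with $16\kappa^2(2\gamma)^g<1/2$. We take $b$ so divisible that
\[
n=\gamma a\qquad\text{and}\qquad D=\frac{n}{4\kappa}
\]
are integers. Let $\bL=L\boxtimes L$. Let $E\subset\HH^0(\sT\times\sT,\bL^b)$ be the $K$-vector space with basis
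\[
t^i\,t'^{\,i'}f\boxtimes f'\qquad(0\leqslant i,i'<D,\quad f,f'\in\sB_b).
\]
Its dimension is $M=(\chi a^gD)^2$. We define $|F|_v$ and $h(F)$ for $F\in E$ using this basis. Let $\sD\subset\sT_0\times\sT_0$ be the diagonal. It is smooth of codimension $g+2$ in $\sT\times\sT$.

From now on, $C$ denotes constants that are independent of $m$, $c$ and $b$. All statements are for $b$ sufficiently large in terms of all the other data.

\begin{proposition}\label{prop:siegel}
There is a nonzero $F\in E$ with $h(F)\leqslant Ca$ that vanishes to order at least $n$ along $\sD$.
\end{proposition}

\begin{proof}
Let $E'\subset E$ be the subspace defined by the vanishing condition. Geometrically, the conormal bundle of $\sD$ is an iterated extension of $g+2$ trivial line bundles, and $\bL^b|_\sD=L^{2b}$. So $E'$ has codimension at most
\[
\chi(2a)^g\binom{n+g+1}{g+2}.
\]
As $b\to\infty$, the ratio of this number to $M$ tends to $16\kappa^2(2\gamma)^g/(\chi\,(g+2)!)$. Hence the codimension is at most $M/2$.

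We bound $h(E')$ by descending from $E_{\bar K}$ to $E'_{\bar K}$ one dimension at a time. Let $E_1\supsetneq E'_{\bar K}$ be a subspace. Let $j<n$ be the least order along $\sD$ of an element of $E_1$. Some element of $E_1$ has order exactly $j$ at a point $(x,x)$ with $x$ special. So for a suitable monomial of degree $j$ in the chart $\iota_x\times\iota_x$, its Taylor coefficient is a nonzero linear map
\[
\lambda\colon E_1\longrightarrow\bL^b_{(x,x)}.
\]
This map does not depend on a choice of frame, because all terms of lower degree vanish. Its kernel $E_2$ contains $E'_{\bar K}$.

By Cauchy's inequality and Lemmas~\ref{lem:charts} and~\ref{lem:basis}, the operator norms of $\lambda$ satisfy
\[
\log\|\lambda\|_v\leqslant n\log(1/r_v)+2C_vb+O_v(1).
\]
Using (M2), we get
\[
h(E_2)=h(E_1)+\sum_v\log\|\lambda\|_v\leqslant h(E_1)+Ca.
\]
Since $h(E)=0$, it follows that $h(E')\leqslant Ca\cdot M/2\leqslant Ca\dim E'$.

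Now $E'$ defines a subbundle of degree $-h(E')$ of the trivial bundle on the completion of $B$. By Riemann--Roch, it has a nonzero section after twisting by a divisor of degree at most $h(E')/\dim E'+g(B)$. This section is the required $F$.
\end{proof}

\section{Torsors with an analytic section of small growth}\label{sec:torsors}

In this section we prove the criterion on which the paper rests. We state it first and then prove it in three steps.

\begin{theorem}\label{thm:criterion}
Assume that every open subgroup of $\pi_1(S_{\bar K})$ acts absolutely irreducibly on $V_\ell\sA$. Fix a place $s$ of $K$. There are a connected affinoid $U\subset S^{\mathrm{an}}_{K_s}$ and an integer $N_0$ with the following property.

For any $Q_1,\dots,Q_r\in\sA(U)$ there is $\varepsilon>0$ such that, whenever $m\geqslant1/\varepsilon$ is a power of $\ell$ and $c\in\HH^1(S,\sA[m])$ satisfies
\[
c|_U=\partial\Big(\sum_in_iQ_i\Big),\qquad n_i\in\Z,\quad|n_i|\leqslant\varepsilon m,
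\]
the class of $\sT_c$ in $\HH^1(\bar K(t),\sA)$ has order at most $N_0$.
\end{theorem}

\begin{notation}
Scale $q$ to have Gauss norm $1$ at $s$, and put $R(t)=t^\kappa/q(t)$. The morphism $R\colon S\to\mathbb A^1$ is finite, and its only zero is $t=0$. For an integer $T\geqslant1$, put
\[
U=\{|R|_s\leqslant e^{\kappa T}\}.
\]
This is a connected affinoid, and $|t|_s\leqslant e^{\kappa T}$ on it. The $\varphi_i$ of Lemma~\ref{lem:polydisc} are integral over $K[R]$. So there is an integer $C_1\geqslant1$, independent of $T$, with $e^{-C_1T}<\rho(t)$ on $U$. Put
\[
T'=(C_1+1)T,\qquad\eta=\frac{\gamma}{8(C_1+1)},\qquad j=\lfloor\eta a\rfloor,\qquad d=2g.
\]

Let $z,w$ be algebraically independent over $k$. Let $k'$ be an algebraic closure of $k(z,w)$, and put $K'=k'(B)$. We regard $z$ and $w$ as $K'$-points of $S$. Then $|R(z)|_s=|R(w)|_s=1$. From now on, places are those of $K'$. This does not change $h(F)$. Put
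\[
\bA=\sA_z\times\sA_w,\qquad\bT=\sT_z\times\sT_w,\qquad\theta=\Theta\boxtimes\Theta.
\]
Thus $\bT$ is the generic fibre of $\sT\times\sT$, extended to $K'$. In particular $F|_\bT\neq0$. Finally, put
\[
P'=P_z(e^{-T'})\times P_w(e^{-T'})\subset\bA(\C_s).
\]
\end{notation}

The data are chosen in the order $T$, then $Q_i$, then $\varepsilon$, then $(m,c)$, and finally $b$. The constants $C$ are independent of all of them. Let $\sigma$ be a section of $\sT$ over $U$ with $\pi\sigma=\sum n_iQ_i$. Put $\sigma_*=(\sigma(z),\sigma(w))\in\bT(\C_s)$.

\subsection{The Schwarz lemma}

\begin{lemma}\label{lem:schwarz}
If $\varepsilon$ is small enough in terms of $T$ and the $Q_i$, then on $\sigma_*+P'$ we have
\[
\log\|F\|_s\leqslant\log|F|_s-nT/2+Ca.
\]
\end{lemma}

\begin{proof}
Say that a metrised line bundle $\mathscr N$ on an affinoid has \emph{distortion} at most $\delta$ if each of $\mathscr N$ and $\mathscr N^{-1}$ has finitely many sections $\phi_i$ with $\big|\log\max_i\|\phi_i\|\big|\leqslant\delta$. Distortion is subadditive under tensor products and does not increase under pull-back. It is finite for pull-backs of $\Theta$, by (M1).

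Let $W=U\times\{|u|\leqslant e^{-C_1T}\}$, and define $\Psi\colon W\to\sT$ by $\Psi(t,u)=\sigma(t)+y(t,u)$. Multiplication by $m$ preserves the polydisc. So $\Psi^*L$ is a pull-back of $\Theta_{y+\sum n_iQ_i}$ under a self-map of $W$. By \eqref{eq:cube}, its distortion is at most $C_2(1+r\varepsilon m)^2$, where $C_2$ depends only on $T$ and the $Q_i$. Since $m\geqslant1/\varepsilon$, the distortion of $\Psi^*L^b$ is at most $C_2(r+1)^2\varepsilon^2a$. This is at most $a$ for small $\varepsilon$.

Next apply Lemma~\ref{lem:basis} over $U$. Its constant $C_s$ depends on $T$, but $C_sb=C_sa/m^2\leqslant a$ for small $\varepsilon$. Since $2D\kappa=n/2$, we obtain
\begin{equation}\label{eq:sup}
\log\|F\|_s\leqslant\log|F|_s+nT/2+Ca\qquad\text{over }U\times U.
\end{equation}

The map $\Psi\times\Psi$ sends the origin to $(\sigma(0),\sigma(0))$, which lies on $\sD$. So the pull-back of $F$ vanishes to order at least $n$ at the origin. Multiplying it by sections of the inverse bundle gives functions on $W\times W$, at the cost of the distortion. By \eqref{eq:sup}, it therefore suffices to prove the following claim. If a function $f$ on $W\times W$ vanishes to order $n$ at the origin, then
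\[
|f(z,u,w,u')|\leqslant e^{-nT}\sup|f|\qquad\text{for }|u|,|u'|\leqslant e^{-T'}.
\]

Let $\Gamma$ be the normalisation of the reduced affinoid curve
\[
\{(\mu,t,t'):|\mu|\leqslant e^T,\ R(t)=\mu^\kappa R(z),\ R(t')=\mu^\kappa R(w)\}.
\]
It is finite and flat over the $\mu$-disc, and it maps to $W\times W$ by $(t,\mu u,t',\mu u')$. At each point above $\mu=0$, the functions $t$ and $t'$ vanish to the same order as $\mu$. Hence $f/\mu^n$ is regular on $\Gamma$. Its supremum is attained on the Shilov boundary, where $|\mu|=e^T$. Evaluating at a point above $(1,z,w)$ proves the claim.
\end{proof}

\subsection{A point of high multiplicity}

We first turn the derivatives of $F$ into global sections. For $x\in\bT$ and $y\in\bA$, formula \eqref{eq:cube} gives an isometry
\[
\bL^b_{x+y}\otimes\bL^b_{x-y}\cong\bL_x^{2b}\otimes\theta_y^{2a}.
\]
We now write $u$ for the $d$ coordinates on $\bA$ at the origin, and $X_0$ for the frame $X_0\boxtimes X_0$ of $\theta$. Let $\sB'_b$ be the basis $\sB_b\boxtimes\sB_b$ of $\HH^0(\bT,\bL^b)$. For $H\in\sB'_b$, define $G_{H,\tau}\in\HH^0(\bT,\bL^{2b})$ by
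\[
F(x+y)H(x-y)=X_0(y)^{2a}\sum_\tau G_{H,\tau}(x)\,u(y)^\tau.
\]
Let $W_i$ be the span of the $G_{H,\tau}$ with $|\tau|\leqslant i$. Since $\bL^b$ is globally generated, the base locus of $W_i$ is
\[
Z_i=\{x\in\bT:F|_\bT\text{ has multiplicity greater than }i\text{ at }x\}.
\]

\begin{lemma}\label{lem:multiplicity}
There is a value of $T$, depending only on $(\sA,\Theta)$ and $s$, for which $Z_j$ is not empty.
\end{lemma}

\begin{proof}
Suppose that $Z_j$ is empty. Put $b'=2b(d+2)$ and $a'=b'm^2$. Choose $d+1$ elements of $W_j$ without a common zero. Their Koszul complex, twisted by $\bL^{b'}$, consists of sums of ample line bundles, and these have no higher cohomology on $\bT$. So the multiplication map
\[
W_j\otimes\HH^0(\bT,\bL^{b'-2b})\longrightarrow\HH^0(\bT,\bL^{b'})
\]
is surjective. Hence its target, of dimension $M'=\chi^2a'^d$, has a basis $e_1,\dots,e_{M'}$ consisting of products $G_{H,\tau}H'$ with $|\tau|\leqslant j$ and $H'\in\sB'_{b'-2b}$.

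Apply Cauchy's inequality in $y$, using Lemmas~\ref{lem:polydisc}(1) and~\ref{lem:basis}. This gives
\begin{equation}\label{eq:global}
\log\sup_\bT\|e_i\|_v\leqslant\log|F|_v+\beta_v,\qquad\sum_v\beta_v\leqslant Ca,
\end{equation}
with $\beta_v\geqslant0$. At $s$ we can also apply it on the subgroup $P'$. By Lemma~\ref{lem:schwarz},
\begin{equation}\label{eq:local}
\log\|e_i\|_s\leqslant\log|F|_s-nT/2+jT'+Ca\qquad\text{on }\sigma_*+P'.
\end{equation}

Over $\C_s$, identify $\bA$ with $\bT$ by $y\mapsto\sigma_*+y$. By \eqref{eq:cube}, the bundle $\bL^{b'}$ is then isometric, up to a constant metrised line, to $\theta_y^{a'-1}\otimes\theta_{y+Q}$, where $Q=b'm\,\pi(\sigma_*)$. Let $X_Q$ be a product of two coordinates, one on each factor, that are of maximal size at $Q$. Put
\[
f_0=X_0(y)^{a'-1}X_Q(y+Q).
\]
Take $T$ so large that $e^{-T'}\leqslant\rho_0$ for both $z$ and $w$, in the notation of Lemma~\ref{lem:polydisc}(2). By that lemma and (M1), we have $\log\|f_0\|_s\geqslant-C$ on $P'$. For $|\tau|\leqslant j$, the product $u^\tau f_0$ is a global section, and $\log\|u^\tau f_0\|_s\leqslant Ca$ everywhere.

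Expand $e_i/f_0=\sum_\tau c_{i\tau}u^\tau$ on $P'$, and put
\[
e_i'=\sum_{|\tau|\leqslant j}c_{i\tau}u^\tau f_0,\qquad e_i''=e_i-e_i'.
\]
We have $2jT'\leqslant nT/4$. So \eqref{eq:local} and Cauchy's inequality give
\[
\log\sup\|e_i'\|_s\leqslant\log|F|_s-nT/4+Ca,\qquad\log\sup\|e_i''\|_s\leqslant\log|F|_s+Ca.
\]
The $e_i''$ vanish to order greater than $j$ at the origin. They therefore lie in a subspace of codimension $I=\binom{j+d}{d}\geqslant(\eta a)^d/d!$.

Choose pairs of special points $x_1,\dots,x_{M'}\in\bT$ with $\Delta=\det(e_i(x_l))\neq0$. At $s$, expand $\Delta$ by multilinearity, using $e_i=e_i'+e_i''$. A nonzero term has at least $I$ rows of the form $e_i'$. So
\[
\log\|\Delta\|_s\leqslant M'(\log|F|_s+Ca)-InT/4.
\]
At the other places use \eqref{eq:global}. By (M2) and Proposition~\ref{prop:siegel},
\[
0=\sum_v\log\|\Delta\|_v\leqslant CaM'-InT/4.
\]
This gives
\[
T\leqslant\frac{4C\,d!\,\chi^2(2d+4)^d}{\gamma\eta^d}.
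\]
Any larger value of $T$ yields a contradiction.
\end{proof}

\subsection{The zero estimate and the order of the torsor}

Fix $T$, and hence $U$, as in Lemma~\ref{lem:multiplicity}. Let $\Omega$ be an algebraic closure of $\bar K(z,w)$, and put $G=\Aut(\Omega/\bar K(z,w))$. We work over $\Omega$. We also write $\theta$ for the numerical class $\bL/m^2$ on $\bT$.

\begin{lemma}\label{lem:zero}
There is a nonzero effective $G$-stable cycle $Z$ on $\bT$, of pure dimension $\nu<d$, with $\theta^\nu\cdot Z\leqslant N_1$. Here $N_1=(4d/\eta)^d\,(\theta^d)$.
\end{lemma}

\begin{proof}
Put $h=\lfloor j/d\rfloor$, so that $h\geqslant\eta a/(2d)$. The sets
\[
Z_0\supseteq Z_h\supseteq\dots\supseteq Z_{dh}
\]
are nonempty, $G$-stable, and of dimension less than $d$. So two consecutive ones, $Z_{ih}$ and $Z_{(i+1)h}$, have the same dimension $\nu$. Let $Z$ be the sum of the $\nu$-dimensional components of $Z_{(i+1)h}$.

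These are also components of $Z_{ih}$. So they are isolated components of the intersection of $d-\nu$ general members of $W_{ih}$. By the definition of the $G_{H,\tau}$, each of these members vanishes to order at least $h$ at every point of $Z$. Hence the intersection multiplicities are at least $h^{d-\nu}$. Since $\bT$ has trivial tangent bundle, all other contributions to the intersection have nonnegative degree \cite[\S\S12.2, 12.4]{Fulton}. Therefore
\[
h^{d-\nu}(\theta^\nu\cdot Z)\leqslant(2a)^{d-\nu}(\theta^d).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:criterion}]
The group $G$ surjects onto $\pi_1(S_{\bar K})\times\pi_1(S_{\bar K})$. By the irreducibility hypothesis, $\End(\bA_\Omega)=\Z\times\Z$.

Let $Z$ be as in Lemma~\ref{lem:zero}, and put $N=\theta^\nu\cdot Z$. For $x\in\bT(\Omega)$, let $\theta_x$ be the line bundle on $\bT$ obtained from $\Theta\boxtimes\Theta$ through $y\mapsto x+y$. Let $\sm$ denote the sum map from zero-cycles of degree $0$ on $\bT$ to $\bA(\Omega)$. Define a $G$-equivariant map $\Phi\colon\bT(\Omega)\to\bA(\Omega)$ by
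\[
\Phi(x)=\sm\big(c_1(\theta_x)^\nu\cap Z-N[x]\big).
\]

Fix $x\in\pi^{-1}(0)$, and put $\mathscr P_y=\theta_{x+y}\otimes\theta_x^{-1}\in\Pic^0(\bT)$. If $y$ is torsion, then $c_1(\mathscr P_y)^2$ acts as zero on Chow groups, because $\mathscr P_y$ is both torsion and divisible. Hence
\begin{equation}\label{eq:psi}
\Phi(x+y)=\Phi(x)-\psi(y)\qquad\text{for }y\in\bA[m].
\end{equation}
Here $\psi=N$ if $\nu=0$. Otherwise $\psi=N-\nu\alpha$, where
\[
\alpha(y)=\sm(c_1(\mathscr P_y)\cap\Gamma),\qquad\Gamma=c_1(\theta_x)^{\nu-1}\cap Z.
\]

For a $1$-cycle $\Gamma$ and a divisor $\Xi$ on an abelian variety, the map $y\mapsto\sm(\Gamma\cdot((\Xi+y)-\Xi))$ is an endomorphism of trace $2(\Gamma\cdot\Xi)$ \cite{Matsusaka}. Apply this to the pull-backs $\theta_1,\theta_2$ of $\Theta$ from the two factors. We find that $\alpha=(\alpha_1,\alpha_2)$ with $g\alpha_i=\Gamma\cdot\theta_i\geqslant0$, and $g(\alpha_1+\alpha_2)=N$. So in all cases $\psi=(\psi_1,\psi_2)\in\Z^2$ satisfies
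\[
|\psi_i|\leqslant2N,\qquad\psi_1+\psi_2=(d-\nu)N/g>0.
\]

For $\varsigma\in G$ we have $\varsigma x-x\in\bA[m]$. By \eqref{eq:psi},
\[
\psi(\varsigma x-x)=\Phi(x)-\varsigma\Phi(x).
\]
Thus $\psi$ kills the class of $\bT$ over the perfect closure of $\bar K(z,w)$. So a nonzero integer of size at most $2N_1$ kills the class of $\sT_z$ or of $\sT_w$ over that field. These classes are $\ell$-primary, so a purely inseparable extension does not change their order. A purely transcendental extension does not change it either, since torsors are proper. The theorem follows with $N_0=\lceil2N_1\rceil$.
\end{proof}

\section{The variational Tate conjecture}\label{sec:variational}

Here we check the hypothesis of Theorem~\ref{thm:criterion} for the torsors attached to $\xi$, and deduce Theorems~B and~A.

\subsection{Lifting line bundles}

The following lemma is a lifting argument in the style of Elkik \cite{Elkik}.

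\begin{lemma}\label{lem:lift}
Let $\Lambda$ be a Noetherian $\F_p$-algebra that is complete with respect to an element $\varpi$. Let $\sY$ be a projective $\Lambda$-scheme without $\varpi$-torsion. Assume that its fibres have dimension at most $2$, and at most $1$ over $\Lambda[1/\varpi]$. Put $\sY_n=\sY\otimes\Lambda/\varpi^n$. Then there is a power $p^\nu$ such that $\mathscr M^{p^\nu}$ extends to $\sY$ for every line bundle $\mathscr M$ on $(\sY_1)_\red$.
\end{lemma}

\begin{proof}
We have $\HH^3(\sY,\sO)=0$, and $\HH^2(\sY,\sO)$ is killed by some power $\varpi^i$. Let $n>2i$, and put $n'=2(n-i)>n$.

Take a line bundle on $\sY_n$. The obstruction to extending it to $\sY_{n'}$ lies in $\HH^2(\varpi^n\sO/\varpi^{n'}\sO)$. Its image in $\HH^2(\varpi^{n-i}\sO/\varpi^{n'}\sO)$ is the obstruction for the restriction of the bundle to $\sY_{n-i}$. This image is zero. Indeed, the first group is a quotient of $\HH^2(\varpi^n\sO)$, and the map $\HH^2(\varpi^n\sO)\to\HH^2(\varpi^{n-i}\sO)$ is multiplication by $\varpi^i$.

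Iterating, we see that the restriction to $\sY_{n-i}$ extends to the formal completion of $\sY$. By Grothendieck's existence theorem it extends to $\sY$.

Finally, some power of the absolute Frobenius of $\sY_{2i+1}$ factors through $(\sY_1)_\red$. Pulling back along it extends $\mathscr M^{p^\nu}$ to $\sY_{2i+1}$.
\end{proof}

\subsection{Families of surfaces}

\begin{proposition}\label{prop:surfaces}
Theorem~B holds if $X$ is a surface.
\end{proposition}

\begin{proof}
We may replace $B$ by a finite cover and $\sX$ by the closure of $X$. In particular, all fibres of $\sX$ have dimension $2$. After scaling $\xi$, we may assume that it is a compatible system of classes $\xi_m\in\HH^2(\sX,\mu_m)$, where $m$ runs over the powers of $\ell$, and that
\[
\xi|_{(\sX_s)_\red}=\sum_{i=1}^r\lambda_ic_1(\mathscr M_i),\qquad\lambda_i\in\Z_\ell.
\]
Let $\alpha_m\in\Br(X_{\bar K})[m]$ be the image of $\xi_m$. Then $\ell\alpha_{\ell m}=\alpha_m$. By the Kummer sequence, it suffices to show that all $\alpha_m$ vanish. For this it is enough that their orders are bounded.

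\emph{Step 1: the torsors.}
After extending $K$, choose a Lefschetz pencil on $X$ with a rational base point. Let $Y\to S\subset\mathbb A^1_K$ be its smooth part, let $o$ be the section given by the base point, and let $J$ be the relative Jacobian. After shrinking $S$, the quotient of $J$ by the image of $\Pic^0_{X/K,\red}$ is an abelian scheme $\sA$. Its rational Tate module is the space of vanishing cycles. If $\sA\ne0$, its geometric monodromy group is open in the symplectic group (\cite[Thm.\,5.10]{WeilI}, \cite[\S\S4.3--4.4]{WeilII}). So Theorem~\ref{thm:criterion} applies to $\sA$.

Let $S'$ be a connected $S$-scheme. For $\beta\in\HH^2(Y_{S'},\mu_m)$, the class $\beta-\deg(\beta)c_1(o)$ vanishes on the geometric fibres. By the Leray spectral sequence it defines an element of $\HH^1(S',J[m])$. Let
\[
\cl(\beta)\in\HH^1(S',\sA[m])
\]
be its image. For a line bundle $\mathscr M$ on $Y_{S'}$, we have $\cl(c_1(\mathscr M))=\pm\partial Q$, where $Q\in\sA(S')$ is the image of $\mathscr M(-\deg(\mathscr M)\,o)$. Put $c_m=\cl(\xi_m)\in\HH^1(S,\sA[m])$. Up to sign, the class of $\sT_{c_m}$ over $\bar K(t)$ is the image of $\alpha_m$ under
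\begin{equation}\label{eq:brauer}
\Br(X_{\bar K})\hookrightarrow\Br(Y_{\bar K(t)})=\HH^1(\bar K(t),J)\longrightarrow\HH^1(\bar K(t),\sA).
\end{equation}

\emph{Step 2: the kernel of \eqref{eq:brauer} has finite exponent on $\ell$-primary torsion.}
Over $\bar K(t)$ there is an isogeny $J\to\sA\times A_0$ extending the quotient map, where $A_0$ is an abelian variety over $\bar K$. By Artin's theorem \cite[Thm.\,3.1]{BrauerIII}, a class from $\Br(X_{\bar K})$ gives a $J$-torsor that is \'etale locally trivial at every point of $\PP^1_{\bar K}$. So an $m$-torsion class gives an $A_0$-torsor in $\HH^1(\PP^1_{\bar K},A_0)[m]$. This group is a quotient of $\HH^1(\PP^1_{\bar K},A_0[m])=0$. The claim follows.

It remains to bound the orders of the $\sT_{c_m}$ over $\bar K(t)$. We may assume that $\sA\neq0$.

\emph{Step 3: the analytic sections.}
Let $U$ and $N_0$ be given by Theorem~\ref{thm:criterion} for the place $s$. Let $\varpi$ be a uniformiser at $s$. Let $\Lambda\subset\sO(U)$ be a ring of definition that is topologically of finite type over $k[[\varpi]]$. Let $\sY$ be the closure of $Y\times_S\Spec\sO(U)$ in $\sX\times_B\Spec\Lambda$.

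Then $\sY$ satisfies the hypotheses of Lemma~\ref{lem:lift}, and $(\sY_1)_\red$ maps to $(\sX_s)_\red$. So the pull-backs of the $\mathscr M_i^{p^\nu}$ extend to line bundles $\widetilde{\mathscr M}_i$ on $\sY$. By proper base change for the Henselian pair $(\Lambda,\varpi)$ \cite{Gabber}, restriction is an isomorphism
\[
\HH^2(\sY,\mu_m)\cong\HH^2((\sY_1)_\red,\mu_m).
\]
Hence $p^\nu\xi_m|_\sY=\sum\lambda_ic_1(\widetilde{\mathscr M}_i)$. Applying $\cl$ over $U$, we obtain $Q_1,\dots,Q_r\in\sA(U)$, independent of $m$, with
\[
p^\nu c_m|_U=\sum_i\lambda_i\,\partial Q_i.
\]

\emph{Step 4: Dirichlet's theorem.}
Let $\varepsilon$ be the number that Theorem~\ref{thm:criterion} attaches to the $Q_i$, and let $m\geqslant1/\varepsilon$. By the pigeonhole principle, there are integers $n_0,\dots,n_r$ with
\[
1\leqslant n_0\leqslant\lceil1/\varepsilon\rceil^r,\qquad n_0\lambda_i\equiv n_i\pmod m,\qquad|n_i|\leqslant\varepsilon m\quad(1\leqslant i\leqslant r).
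\]
Theorem~\ref{thm:criterion} applies to $c=n_0p^\nu c_m$. So the order of $\sT_{c_m}$ over $\bar K(t)$ is at most $N_0\lceil1/\varepsilon\rceil^r$, independently of $m$.
\end{proof}

\subsection{The general case}

We will use the following averaging argument several times. Let $X'$ be a variety over a field. A Galois-invariant algebraic class on its geometric fibre is a combination of classes of line bundles on $X'$ itself. To see this, take norms of line bundles.

\begin{proof}[Proof of Theorem~B]
The statement is trivial if $\dim X\leqslant1$. By Proposition~\ref{prop:surfaces}, we may assume that $i=\dim X-2$ is positive. Shrink $B$ around $s$ and embed $\sX$ in $\PP^N_B$.

Extend $k$ by the coefficients of $i$ generic linear forms, and pass to the algebraic closure. These forms cut out a family whose generic fibre is a smooth geometrically connected surface. By Proposition~\ref{prop:surfaces}, $\xi$ is algebraic on the geometric generic fibre $\bar X'$ of this family.

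Now $\bar X'$ is also the geometric generic fibre of the incidence variety
\[
\mathscr I\subset X_{\bar K}\times(\PP^{N\vee})^i
\]
over $(\PP^{N\vee})^i$. By averaging, $\xi|_{\bar X'}$ is a combination of classes of line bundles on the generic fibre. These extend to the smooth variety $\mathscr I$. Since $\mathscr I$ is an iterated projective bundle over $X_{\bar K}$, its Picard group is generated by line bundles from the two factors. Hence $\xi|_{\bar X'}$ is the restriction of an algebraic class on $X_{\bar K}$. By the weak Lefschetz theorem, restriction to $\bar X'$ is injective on $\HH^2$. So $\xi|_{X_{\bar K}}$ is algebraic.
\end{proof}

\begin{proof}[Proof of Theorem~A]
After extending the ground field, it suffices to treat closed points. Any two of them are joined by a chain of images of smooth connected curves. So we may assume that $S$ is such a curve. After a finite \'etale cover of $S$, we may treat the connected components of the fibres separately.

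By the hard Lefschetz theorem \cite[Thm.\,4.1.1]{WeilII} and Deligne's criterion \cite{Deligne68}, the Leray spectral sequence of $f$ degenerates. So $\xi$ lifts to $\HH^2(\sX,\Q_\ell(1))$. By Theorem~B, it is algebraic on the geometric generic fibre. By specialisation, it is algebraic on every fibre.
\end{proof}

\section{Applications}\label{sec:applications}

We first draw the consequences for the Tate conjecture, and then those for Tate--Shafarevich groups.

\subsection{The Tate conjecture for divisors}

\begin{proof}[Proof of Corollary~C]
Let $\xi$ be a Galois-invariant class on the geometric fibre of $X$.

(1) The class $\xi$ extends to a section of $\RR^2f_*\Q_\ell(1)$. Its value at the given closed point is Frobenius-invariant, hence algebraic. Now apply Theorem~A.

(2) Let $\sX$ be the total space. By the decomposition theorem \cite{BBD}, $\xi$ lifts to $\HH^2(\sX_{\bar\F},\Q_\ell(1))$. We choose the lift in the generalised $1$-eigenspace of Frobenius.

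Let $Z=\bigcup Z_i$ be the given reduced fibre, and put $Z_{ij}=Z_i\cap Z_j$. The kernel of
\[
\HH^2(Z_{\bar\F},\Q_\ell(1))\longrightarrow\bigoplus_i\HH^2(Z_{i,\bar\F},\Q_\ell(1))
\]
has negative weights. So this map is injective on the generalised $1$-eigenspace. On $Z_i$, that eigenspace equals $\NS(Z_i)\otimes\Q_\ell$, by $\mathrm T^1(Z_i,\ell)$ and \cite[Thm.\,2.9]{Tate}. Thus the lift gives an element of the kernel of
\[
\bigoplus_i\NS(Z_i)\otimes\Q_\ell\longrightarrow\bigoplus_{i<j}\NS(Z_{ij})\otimes\Q_\ell.
\]
This kernel is spanned by tuples of line bundles whose restrictions to the $Z_{ij}$ agree numerically. Over a finite field, numerically trivial line bundles and global units on these varieties are torsion. So a multiple of each tuple glues to a line bundle on $Z$. Hence the lift is algebraic on $Z_{\bar\F}$, and Theorem~B applies.
\end{proof}

\begin{proof}[Proof of Corollary~D]
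Choose $n$ with $nD$ very ample. Choose a smooth $D'\in|nD|$ that meets each component $D_i$ of $D$ in an irreducible proper subset. The pencil spanned by $nD$ and $D'$ has a smooth geometrically connected generic member $X'$.

By Theorem~B and averaging, the class restricts to a combination of prime divisors of $X'$. The components of the base locus are proportional to the restrictions of the $D_i$. Modulo these, every other prime divisor of $X'$ is the restriction of its closure in $X$. So the class agrees on $X'$ with an algebraic class from $X$. We conclude by the weak Lefschetz theorem.
\end{proof}

\subsection{Tate--Shafarevich groups}

\begin{proof}[Proof of Theorem~E]
Put $V=V_\ell\sA$. Call a class in $\HH^1(S',V)$ \emph{Kummer} if it lies in the $\Q_\ell$-span of the Kummer classes of $\sA(S')$. There is an exact sequence
\[
0\longrightarrow\sA(S)\otimes\Q_\ell\longrightarrow\HH^1(S,V)\longrightarrow V_\ell\HH^1(S,\sA)\longrightarrow0,
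\]
and likewise for $S_H$. So we must show that $\xi\in\HH^1(S,V)$ is Kummer if $\xi|_{S_H}$ is.

Let $\sV\to S$ be the dual abelian scheme. For smooth $S'$ mapping to $S$, the space $\HH^1(S',V)$ is the summand of $\HH^2(\sV_{S'},\Q_\ell(1))$ on which $[2]^*$ acts by $2$. The corresponding summand of $\Pic(\sV_{S'})\otimes\Q$ is $\sA(S')\otimes\Q$. So a class is Kummer if and only if it is a combination of Chern classes.

Let $S_{\bar\eta}$ be the geometric generic hyperplane section. By \cite{deJong}, there is an alteration $\sV'$ of $\sV\times_SS_{\bar\eta}$ that is the complement of a simple normal crossings divisor in a smooth projective variety $X$. Spread these data out over a smooth connected variety $\Omega'$ that is finite and surjective over a dense open subset $\Omega$ of the dual projective space. Shrinking $\Omega$, we may assume that $X$ is smooth and projective over $\Omega'$, that the boundary has relative normal crossings, and that every $S_H$ is smooth and geometrically connected. None of this depends on $\xi$.

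The class $\xi$ gives a flat section of the local system $\HH^2(\sV')$ on $\Omega'_{\bar\F}$. It is algebraic at a point above $H$, so it lies in the image of the local system $\HH^2(X)$. The latter is geometrically semisimple \cite[Cor.\,3.4.13]{WeilII}. So the section lifts to a flat section $\tilde\xi$ of $\HH^2(X)$. The kernel of $\HH^2(X)\to\HH^2(\sV')$ is spanned by boundary divisors, so $\tilde\xi$ is algebraic at the point above $H$. By Theorem~A, it is algebraic at the geometric generic point. Restricting to $\sV'$ and pushing forward, we see that $\xi|_{S_{\bar\eta}}$ is Kummer.

By averaging, $\xi|_{S_{\bar\eta}}$ comes from $\sA(S_\eta)\otimes\Q_\ell$. The function field of $S_\eta$ is purely transcendental over that of $S$, so $\sA(S_\eta)=\sA(S)$. After subtracting a Kummer class, we may therefore assume that $\xi|_{S_{\bar\eta}}=0$.

By Bertini's irreducibility theorem \cite[Thm.\,6.3]{Jouanolou}, the map $\pi_1(S_{\bar\eta})\to\pi_1(S_{\bar\F})$ is surjective. So $\xi$ vanishes on $S_{\bar\F}$, and thus lies in $\HH^1(\F,V^{\pi_1(S_{\bar\F})})$. This group is zero, because $V$ has weight $-1$.
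\end{proof}

\begin{proof}[Proof of Corollary~F]
(1) Spread out $\Gamma\to\Spec k$ to a smooth morphism $S\to S_0$ of smooth affine varieties over a finite field, with $A$ extending to an abelian scheme $\sA$ over $S$. Since $k$ is infinite, $\dim S\geqslant2$. Recall that sections of an abelian scheme over a smooth connected base extend from the generic point. So $\HH^1(S,\sA)$ injects into $\HH^1(K,A)$.

We first show that $\Sha_\Gamma(A)(\ell)\subseteq\HH^1(S,\sA)$. Let $c\in\HH^1(K,A[m])$ lift an element of $\Sha_\Gamma(A)[m]$. Then $c$ is unramified along every prime divisor that dominates $S_0$, and it restricts to a Kummer class at the generic point of such a divisor.

Let $Z$ be any other prime divisor. The ramification of $c$ along $Z$ is tame. Choose a divisor $Z'$ that dominates $S_0$ and meets $Z$ transversally at a general point. On the smooth locus of $Z'$, the class $c$ is Kummer, hence unramified. By Abhyankar's lemma, $c$ is unramified along $Z$. By purity, $c$ lies in the finite group $\HH^1(S,\sA[m])$.

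Thus $\Sha_\Gamma(A)(\ell)$ is a subgroup of $\HH^1(S,\sA)$ of finite corank, with finite $\ell$-torsion. Choose a closed point $H\in\Omega$ such that $S_H$ dominates $S_0$. The generic point of $S_H$ lies over a closed point of $\Gamma$. So $\Sha_\Gamma(A)(\ell)$ maps to zero in $\HH^1(S_H,\sA)$. Theorem~E gives $V_\ell\Sha_\Gamma(A)=0$, and hence $\Sha_\Gamma(A)(\ell)$ is finite.

(2) By \cite[Thm.\,A and \S3.3]{EKQ}, the rank conjecture for $\sA$ over the function field of $S$ is equivalent to $V_\ell\HH^1(S,\sA)=0$. The same holds for $S_H$. So the assertion follows from Theorem~E.
\end{proof}

\end{document}
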